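\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}

\title{The Birkhoff conjecture for Kepler billiards at a single energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a Kepler billiard in a strictly convex analytic table has a non-constant analytic first integral on one energy level, then the table is an ellipse with the attracting center at a focus. The energy may be positive, zero or negative, provided the boundary is more curved than the Keplerian arcs tangent to it. No position of the center inside the table is excluded. This settles the Birkhoff--Poritsky conjecture for analytic Kepler billiards, with one energy in place of all.

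The obstruction is local: an analytic integral near a single homoclinic loop already forces an ellipse. This also holds for classical Birkhoff billiards. The proof shows that in any other table a chain of reflections depends rationally on the jets of its ends, and uses this to continue the separatrices to all complex times.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded convex domain whose boundary $\Gamma$ is real-analytic and has curvature $\kappa>0$. These assumptions stand throughout. Let $\gamma(s)$ be the counterclockwise arclength parametrization. A free particle leaving $\gamma(s)$ at an angle $\theta$ with the tangent, and reflected at its next impact, defines the \emph{Birkhoff billiard map} of the cylinder $\mathcal C=\mathbb S^1\times(0,\pi)$.

The Birkhoff--Poritsky conjecture asserts that only ellipses make this map integrable. It is known when the whole cylinder is foliated by essential invariant curves \cite{Bi}, near ellipses \cite{ADK,KS}, for polynomial integrals \cite{BM17,Gl21}, and for centrally symmetric tables foliated up to rotation number $1/4$ \cite{BM22}. Two recent preprints of OpenAI \cite{OA1,OA2} give a proof when a neighborhood of the boundary is foliated.

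In a \emph{Kepler billiard} the particle is attracted by a point of $\Omega$, which we take as the origin. Between impacts,
\[
\ddot q=-\mu q/r^3,\qquad |\dot q|^2=\Lambda:=2(h+\mu/r),\qquad r=|q|,\quad \mu>0,
\]
and collisions with the center are regularized. The arc of energy $h$ tangent to $\Gamma$ at $\gamma(s)$ has curvature $\kappa_0=\mu\,\gamma\wedge\dot\gamma/(r^3\Lambda)$ there. The inequalities $\Lambda>0$ and $\kappa>\kappa_0$ hold on all of $\Gamma$ exactly when
\[
h>h_*:=\max_\Gamma\Big(\frac{\mu\,\gamma\wedge\dot\gamma}{2\kappa r^3}-\frac\mu r\Big).
\]
For these energies the \emph{Kepler billiard map} is an analytic diffeomorphism of $\mathcal C$. The threshold can be negative: it is $-\mu/2R$ for the circle $r=R$. We call $\Gamma$ a \emph{focused ellipse} if it is an ellipse, possibly a circle, with a focus at the origin.

Panov \cite{Pa} found that focused ellipses are integrable at every energy. Takeuchi and Zhao \cite{TZ} asked about the converse, and Baranzini, Barutello, De Blasi and Terracini stated it for analytic tables. As in their paper, \emph{integrable} means that the map has a non-constant real-analytic first integral.

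\begin{conjecture}[{\cite[Conjecture 2]{BBDT}}]
If the Kepler billiard in $\Omega$ is integrable at every energy, then $\Gamma$ is a focused ellipse.
\end{conjecture}

Building on \cite{BDT}, the paper \cite{BBDT} constructs symbolic dynamics at large energies for all positions of the center in a non-elliptic table, with at most one exception. It also exhibits infinitely many tables which have such an exceptional position, and this case is still listed as open in \cite{BT}. The method is perturbative and gives no information at a prescribed energy. At $h=0$, Zhao \cite{Zh} deduced rigidity from \cite{BM22}, assuming a curve of $2$-periodic orbits and an integral without critical points between that curve and the boundary. He expected analogous statements at other energies.

We show that any one energy suffices, with no further assumption on the center or on the integral.

\begin{theorem}\label{thm:main}
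Let $h>h_*$. If the Kepler billiard map at energy $h$ has a non-constant real-analytic first integral on $\mathbb S^1\times(0,\pi)$, then $\Gamma$ is a focused ellipse.
\end{theorem}

\begin{corollary}
Either $\Gamma$ is a focused ellipse, or the Kepler billiard is non-integrable at every energy $h>h_*$. In particular the Conjecture holds.
\end{corollary}

The integral is needed only on a small set. By a \emph{hyperbolic cycle} we mean the union of hyperbolic periodic orbits $O_1,\dots,O_k$, $k\ge1$, and of one connecting orbit from each $O_i$ to $O_{i+1}$, indices being taken modulo $k$. For $k=1$ this is the closure of a homoclinic orbit.

\begin{theorem}\label{thm:local}
Let $T$ be the Birkhoff billiard map of $\Omega$, or its Kepler billiard map at an energy $h>h_*$. Suppose that in a neighborhood of a hyperbolic cycle $T$ has a real-analytic first integral which is nowhere locally constant. Then $\Gamma$ is an ellipse, focused in the Kepler case.
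\end{theorem}

To our knowledge this is new for Birkhoff billiards too. Unlike \cite{OA1,OA2}, it assumes nothing about the dynamics near the boundary. It also restricts smooth integrals.

\begin{corollary}\label{cor:smooth}
Let $T$ be as in Theorem \ref{thm:local}, and let $\Gamma$ not be an ellipse (respectively, a focused ellipse). If a hyperbolic periodic point has a homoclinic orbit, then all derivatives of every $C^\infty$ first integral vanish at that point.
\end{corollary}

\subsection*{Outline of the proofs}
The collision orbits at the farthest points of $\Gamma$ are joined by heteroclinic orbits. The flow of a first integral parametrizes the corresponding separatrices by a time $t$. Near the two ends of a separatrix, this parametrization extends to a left and a right half-plane. The difficulty is to cross the vertical strip between them, since the complexification of $\Gamma$ could have a natural boundary.

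Long chains of reflections jump over the strip. In Section \ref{sec:chains} we prove that, unless $\Gamma$ is already an ellipse of the required kind, the middle of a chain is a \emph{rational} function of the jets of its ends. The parametrization is therefore meromorphic for all $t\in\C$, and $\Gamma$ lies on a rational curve. In Section \ref{sec:rigidity} we compare orders of vanishing in the area form and find a function $g(s)/\sin^2\theta$ with no poles on the continued invariant curves. By the maximum principle it is a first integral. Only ellipses have an integral of this shape.

The closest earlier idea is in \cite{OA1}. There a scaling with coalescing impacts shows that the intermediate lines of a Euclidean chain are algebraic over the jets of its ends, and this is used for analytic continuation. Formula \eqref{eq:scaled} below is a scaling of that kind. No result of \cite{OA1,OA2} is used here. The study of saddle connections in complex time goes back at least to Ushiki \cite{Us}. Section \ref{sub:alg} uses a counting argument modelled on \cite{BW} to reduce to quadrilateral orbits, which were classified in the Euclidean plane in \cite{Gl17}. The dimension count in Section \ref{sub:fin} is in the style of Ax \cite{Ax}. For Birkhoff billiards, the last step is the characterization of conics by the Joachimsthal integral \cite{AT}.

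\section{Preliminaries and asymptotic estimates}

The Levi-Civita substitution $q=w^2$ and a change of time turn the Kepler motion into
\begin{equation}\label{eq:LC}
\ddot w=hw,\qquad |\dot w|^2=\mu+h|w|^2 .
\end{equation}
The substitution preserves angles and replaces $\Gamma$ by a centrally symmetric curve $\tilde\Gamma$, which is an ellipse exactly when $\Gamma$ is a focused ellipse. For $h=0$ we get the Birkhoff billiard in $\tilde\Gamma$. It is thus enough to treat two cases, which we do in parallel: the \emph{Kepler case}, with $h\ne0$, and the \emph{Birkhoff case}, with $\Lambda=1$ and $\kappa_0=0$. We call $\Gamma$ \emph{elliptic} if it is a focused ellipse in the first case and an ellipse in the second.

Write $p=\dot q$. The billiard map $T$ preserves the area form $\omega=d(p\cdot dq)$. Since $\kappa>\kappa_0$, it extends analytically across $\theta=0$, with
\[
T^j(s,\theta)=\Big(s+\frac{2j\theta}{\kappa-\kappa_0}+O(\theta^2),\ \theta+O(\theta^2)\Big).
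\]
In particular the parameters $s_i,s_j$ of two different impacts are functionally independent.

\subsection{The space of orbits}
Scalar products are extended bilinearly to $\C^2$. In the Kepler case put $2a=-\mu/h$ and $\mathcal S=\{(q,r)\in\C^3: q\cdot q=r^2\}$. We regard $\Gamma$ as a curve on this cone. To a point $P=(q,r)$ with $r\neq0$ and a velocity with $p\cdot p=\Lambda$ we attach the angular momentum $L$ and the second focus $F$:
\[
L=q\wedge p,\qquad hF=L\,(p_2,-p_1)-\mu q/r .
\]
We call $\ell=(F,L)$ the \emph{orbit}. The map $(P,p)\mapsto\ell$ is constant along trajectories, and it is a submersion to the smooth quadric $\mathcal O=\{h^2F\cdot F=\mu^2+2hL^2\}$. The points of $\ell$ form the plane section of $\mathcal S$ given by
\begin{equation}\label{eq:inc}
hF\cdot q+\mu r=L^2,\qquad\text{equivalently}\qquad (F-q)\cdot(F-q)=(2a-r)^2 .
\end{equation}
Where $L\ne0$, this section is a smooth conic, $F$ is a local coordinate on $\mathcal O$, and $p$ is a rational function of $(P,\ell)$. In the Birkhoff case $\mathcal S=\C^2$, and $\mathcal O$ is the space of oriented lines $\ell=(p,L)$.

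In both cases the incidence relation is linear in homogeneous coordinates of $P$, and we write it $\langle\ell,P\rangle=0$. The \emph{pencil} of a point $P$, possibly at infinity, is the curve of orbits through $P$. A \emph{mirror} is a germ of smooth curve in $\mathcal S$ on which $dq\cdot dq$, $\Lambda$ and, in the Kepler case, $r$ do not vanish. Reflecting $p$ in the tangent of a mirror at $P$ is an involution of the pencil of $P$. It is rational in $\ell$, $P$ and the slope of the mirror. The \emph{dual curve} of a mirror is the set of its tangent orbits.

Let $P(s)$ be the point of $\Gamma$ with parameter $s$, and $\ell(s)$ the positively oriented orbit tangent there. The next lemma is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:pencils}
The curve $\ell(s)$ is immersed, and the pencil of $P(s)$ is tangent to it at $\ell(s)$. In the Birkhoff case no other pencil is. In the Kepler case exactly one other is, that of a finite real point $P^*(s)$. In suitable local coordinates $(u,y)$ on $\mathcal O$, with $\ell(s)=(s,0)$, these pencils are
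\[
y=m(s)(u-s)^2+\cdots,\qquad y=m^*(s)(u-s)^2+\cdots,\qquad\text{where }0<m<m^* .
\]
\end{lemma}

Tangency means $\langle\dot\ell,P^*\rangle=0$. Differentiating this and the incidence relation gives $\langle\dot\ell,\dot P^*\rangle=-\langle\ddot\ell,P^*\rangle\neq0$ and $\langle\ell,\dot P^*\rangle=0$. So $P^*$ traces a regular curve $\Gamma^*$, also tangent to all the orbits $\ell(s)$.

\begin{lemma}\label{lem:graze}
Let $M$ be a mirror in a small holomorphic deformation of an arc of $\Gamma$, with dual curve $y=e(u)$. A nearby orbit meets $M$ at two points, which correspond to the two values of $\delta=\sqrt{y-e(u)}$. The reflection there is holomorphic in $u$, $\delta$ and the parameters, and has the form
\[
u\mapsto u+b(u)\,\delta+O(\delta^2),\qquad y-e(u)\mapsto \delta^2+O(\delta^3).
\]
For $M=\Gamma$ one has $b=2/\sqrt m$. For $M=\Gamma^*$ the same formula holds with $b^*=2/\sqrt{m^*}$, and $0<b^*<b$ for real $u$.
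\end{lemma}
\begin{proof}
Parametrize $M$ by the abscissa $v$ of its tangent orbit. The corresponding pencil is $y-e(u)=m(v)(u-v)^2+\cdots$ with $m\ne0$. Hence $u$ and $\delta=\sqrt m\,(v-u)+\cdots$ are coordinates on the surface of incident pairs. The reflection is a non-trivial involution of each pencil which fixes the tangent orbit. It therefore sends $u-v$ to $v-u+O((u-v)^2)$.
\end{proof}

Now take $n$ mirrors tending to $\Gamma$ as $\eps\to0$, with dual curves $y=\eps e_j(u)+o(\eps)$. By Lemma \ref{lem:graze}, the composition of the $n$ reflections continues holomorphically along all paths in a region $C|\eps|<|y|<C^{-1}$. In the variable $Y=y/\eps$ it reads
\begin{equation}\label{eq:scaled}
(u,Y)\mapsto\Big(u+\sqrt\eps\;b(u)\sum_{j=1}^n\sqrt{Y-e_j(u)}+o(\sqrt\eps),\ Y+o(1)\Big).
\end{equation}
This holds along any fixed path avoiding the curves $Y=e_j(u)$. The sign of the $j$-th root selects the impact point on the $j$-th mirror.

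\subsection{Saddle cycles and chords}
The farthest points of $\Gamma$ may be degenerate maxima, so we need a notion slightly wider than that of hyperbolic cycle.

\begin{definition}
A \emph{saddle cycle} is a non-empty finite union of periodic orbits in $\mathcal C$ and of orbits connecting them, such that each periodic point $A$, of period $k$, is of one of two types:
\begin{itemize}
\item[(H)] $A$ is hyperbolic, some connecting orbit leaves it, and some connecting orbit arrives at it;
\item[(P)] $DT^k(A)$ is unipotent but not the identity, and two connecting orbits leave $A$ on opposite sides of the line $s=s(A)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:cycle}
If $\Gamma$ is not a circle centered at the origin, the Kepler billiard map has a saddle cycle for every $h>h_*$, including $h=0$.
\end{lemma}

This is a consequence of Aubry--Mather theory; see Appendix \ref{app:A}.

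Next, in the Kepler case, let two points of $\mathcal S$ have Levi-Civita lifts $w_0,w_1$, and put
\[
\Delta=(2a-r_0)(2a-r_1)-(w_0\wedge w_1)^2 .
\]
By \eqref{eq:inc}, the second foci of the orbits through both points are the intersections of two circles. Since $|q_0-q_1|^2-(r_0-r_1)^2=4(w_0\wedge w_1)^2$, Heron's formula shows that this quadratic problem has discriminant $16(w_0\wedge w_1)^2\Delta$.

\begin{lemma}\label{lem:square}
Let $\Gamma$ be algebraic, and let $\hat X$ be a connected compact Riemann surface covering its complexification, on which $w$ is meromorphic. If $\Delta$ is the square of a rational function on $\hat X\times\hat X$, then $\Gamma$ is a focused ellipse.
\end{lemma}
\begin{proof}
Let $\Delta=R^2$. The functions $R\pm i\,w_0\wedge w_1$ have product $(2a-r_0)(2a-r_1)$. Their poles, and hence their zeros, lie on horizontal and vertical curves. So they split as $f_\pm(s_0)g_\pm(s_1)$, and
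\[
2i\,w_0\wedge w_1=f_+g_+-f_-g_- .
\]
As $s_1$ varies, the left side spans the two-dimensional space of linear forms in $w_0$. Thus $f_\pm$ are linear forms in $w$. Since $f_+f_-$ is proportional to $2a-w\cdot w$ and $a\ne0$, a quadratic form is a non-zero constant on $\tilde\Gamma$. Hence $\tilde\Gamma$ is an ellipse.
\end{proof}

\section{Reconstruction of a chain from its ends}\label{sec:chains}

Let $P_j$ be the impact point of $T^j(s,\theta)$, and $\ell_j$ the orbit leaving it. Thus $\ell_{j-1}$ is reflected into $\ell_j$ at $P_j$. Their coordinates belong to the field $\mathcal M$ of complex-valued meromorphic functions near $\mathbb S^1\times[0,\pi)$. Derivatives with respect to $\ell_j$ are taken in any two independent coordinates of $\ell_j$.

\begin{theorem}\label{thm:det}
Suppose that $\Gamma$ is not elliptic, and let $N\ge1$. Then $P_0$ and $\ell_0$ are rational functions of finitely many $\ell_j$ with $|j|\ge N$ and of their derivatives with respect to $\ell_{-N}$.
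\end{theorem}

Write $\Gamma$ locally as $q=(x,f(x))$. Let $z=(x,r,f,f',f'',\dots)$ be its jet, with $r$ omitted in the Birkhoff case, and let $z_j$ be the jet at $P_j$. The field $\C(z)$ has transcendence degree $1+\rho$ for some $0\le\rho\le\infty$, and $\rho=0$ means that $\Gamma$ is algebraic. We treat $\rho=0$ in Section \ref{sub:alg}. For $\rho>0$ we prove the following statement, which gives Theorem \ref{thm:det} on taking $n=2N$ and shifting indices.

\begin{proposition}\label{prop:trans}
Let $\rho>0$ and $K=\C(\ell_0,z_1,\dots,z_n)$. Let $E\subset K$ be generated by $\ell_0$, $\ell_n$ and all derivatives of $\ell_n$ with respect to $\ell_0$. Then $E=K$.
\end{proposition}

Finite $\rho$ is treated in Section \ref{sub:fin}, and $\rho=\infty$ in Appendix \ref{app:B}.

\subsection{Competing chains}
A \emph{competitor} of length $n$ is a sequence
\[
\ell_0=\ell'_0,\ P'_1,\ \ell'_1,\ \dots,\ P'_n,\ \ell'_n=\ell_n
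\]
with coordinates algebraic over $\mathcal M$, such that each $P'_j$ has rank one and traces a mirror which reflects $\ell'_{j-1}$ into $\ell'_j$ at $P'_j$. By Puiseux's theorem, for generic real $s_*$ these coordinates are meromorphic in $(s,\theta^{1/k})$ near $(s_*,0)$, for some $k$. Moreover the $P'_j$ are holomorphic there as maps to the projective closure of $\mathcal S$. We move $s_*$ off discrete sets when needed.

\begin{lemma}\label{lem:comp}
Suppose that $\ell'_{j-1}(s,0)=\ell(s)$. Then the $j$-th reflection of the competitor is either
\begin{itemize}
\item \emph{grazing}: its mirror is $\Gamma$ or $\Gamma^*$, and it is given by Lemma \ref{lem:graze}; or
\item \emph{transversal}: its mirror is transversal to $\ell(s_*)$, and it is biholomorphic on a full neighborhood of $\ell(s_*)$ and moves this orbit.
\end{itemize}
A competitor coincides with the true chain if all its reflections are grazing, and whenever $n\le2$.
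\end{lemma}
\begin{proof}
Let $P'(s)=P'_j(s,0)$. If $\langle\dot\ell,P'\rangle\equiv0$, then $P'$ is $P$ or $P^*$ by Lemma \ref{lem:pencils}. Otherwise $\langle\ell,\dot P'\rangle=-\langle\dot\ell,P'\rangle\ne0$ at generic $s_*$. In either case $P'(s)$ is not constant. Since $P'_j$ has rank one, its mirror is the curve traced by $P'(s)$, and $P'(s_*)$ is a generic point of it. This gives the alternative.

If all reflections are grazing, they displace $u$ by $b_j\sqrt y+O(y)$ with $b_j\in\{\pm b,\pm b^*\}$. Comparison with the true chain gives $\sum b_j=nb$. As $0<b^*<b$, all $b_j$ equal $b$. So the mirrors and impact points are the true ones.

If $n=1$, the reflection fixes $\ell(s)$ and is therefore grazing. If $n=2$, apply the alternative to the first reflection and to the inverse of the second. If one of them is grazing, then $\ell'_1(s,0)=\ell(s)$ and so is the other. If both were transversal, $\ell_0\mapsto\ell_2$ would be holomorphic at $y=0$. This is false, because it displaces $u$ by $2b\sqrt y+O(y)$.
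\end{proof}

\subsection{Algebraic boundaries}\label{sub:alg}
Let $\rho=0$, and let $X\subset\mathcal S$ be the irreducible curve containing $\Gamma$. Put $K_J=\C(\ell_j:j\in J)$, and let $\bar K$ be an algebraic closure of $K_\Z$. It is algebraic over each $\C(\ell_j)$. Extend the shift $\ell_j\mapsto\ell_{j+1}$ to an automorphism $S$ of $\bar K$. Let $\mathcal G$ be the group of $\C$-automorphisms of $\bar K$ which fix all but finitely many $\ell_j$. It is normalized by $S$. Put $V_j=\mathcal G\ell_j$.

It suffices to prove that $V_0=\{\ell_0\}$. Indeed, Galois theory then puts every $\ell_i$ in $K_{\{|j|\ge N\}}$. The point $P_0\in\ell_{-1}\cap\ell_0$ is algebraic over the field generated by $\ell_{-1},\ell_0$ and their derivatives. Its conjugates give, after a shift, competitors of length one. By Lemma \ref{lem:comp}, $P_0$ belongs to that field.

\smallskip\noindent\emph{Step 1: $V_0$ is finite.}
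Call a finite sequence in $\mathcal O(\bar K)$ \emph{admissible} if it is the image of $(\ell_0,\dots,\ell_k)$ under a $\C$-embedding $K_{[0,k]}\to\bar K$. Such embeddings extend to automorphisms of $\bar K$.

By shift invariance, the degrees $[K_{[0,k+1]}:K_{[0,k]}]$ do not increase with $k$. So they equal some $d$ for $k\ge k_0$. For such $k$ the fields $K_{[0,k]}$ and $K_{[k-k_0,k+1]}$ are linearly disjoint over $K_{[k-k_0,k]}$, and embeddings which agree there can be glued. Hence a long sequence is admissible as soon as all its blocks of $k_0+2$ terms are.

Admissible sequences are therefore the paths in a directed graph of out-degree $d$, whose vertices are the admissible blocks of $k_0+1$ terms. Automorphisms act transitively on the paths of each length. Consider the paths of length $n$ with the same endpoints as a given one. Let $D_n$ be their number, and $e_n$ the number of their second vertices. Then
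\[
D_n=e_nD_{n-1},\qquad e_n\le e_{n+1}\le d .
\]
So $D_n=Ce^n$ for large $n$, where $e=\lim e_n$. The paths of length $2n$ with given endpoints then have $D_{2n}/D_n^2=1/C$ middle vertices. Any finitely many elements of $\mathcal G$ fix the vertices of the true path at the positions $\pm n$, for $n$ large. Hence $|V_0|\le1/C$.

\smallskip\noindent\emph{Step 2: a quadrilateral.}
Assume $|V_0|>1$. Let $N_j$ be the kernel of the action of $\mathcal G$ on $V_j$. These normal subgroups are permuted by $S$, so they have the same finite index.

Suppose $N_0=N_1$. Then $S$ induces an automorphism of the finite group $\mathcal G/N_0$, of some order $k$. Each $g\in\mathcal G$ acts on $V_0$ as $S^{-kj}gS^{kj}$ does, and the latter fixes $\ell_0$ for large $j$. This contradicts $|V_0|>1$.

So neither of $N_0,N_1$ contains the other. A normal subgroup which acts non-trivially on a transitive set has no fixed point in it. Hence there are $g\in N_0$ and $g'\in N_1$ with $g\ell_1\ne\ell_1$ and $g'\ell_0\neq\ell_0$. Applying $g$, $g'$ and $g'g$ to $(\ell_0,\ell_1)$, we see that each of $\ell_0,g'\ell_0$ is reflected into each of $\ell_1,g\ell_1$ at a point of $X(\bar K)$. Reflections are involutions, so we have two different chains with the same ends:
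\begin{equation}\label{eq:quad}
\ell_1\to\ell_0\to g\ell_1,\qquad \ell_1\to g'\ell_0\to g\ell_1 .
\end{equation}

\smallskip\noindent\emph{Step 3: contradiction.}
The impact points $P_1,gP_1$ of the first chain are distinct, because $\ell_1\ne g\ell_1$. Their pencils are distinct lines, or distinct circles of non-zero radius, so $\ell_0$ is algebraic over them. Hence $(P_1,gP_1)$ is a generic point of $X\times X$, and so is $(P_0,P_1)$.

Up to orientation, the orbit through a generic pair is unique in the Birkhoff case. In the Kepler case there are two, and they are conjugate over $\C(X\times X)$ by Lemma \ref{lem:square}, since $\Gamma$ is not elliptic. So, after reversing all orientations if necessary, an automorphism of $\bar K$ takes $(P_1,\ell_0,gP_1)$ to $(P_0,\ell_0,P_1)$. It takes the first chain in \eqref{eq:quad} to $\ell_{-1}\to\ell_0\to\ell_1$, and the second to a different chain with the same ends. This contradicts Lemma \ref{lem:comp} with $n=2$. \qed

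\subsection{Boundaries satisfying a differential equation}\label{sub:fin}
We prove Proposition \ref{prop:trans} for $1\le\rho<\infty$. Now $f$ solves an algebraic differential equation of minimal order $\rho$, and we may cut the jet $z$ at order $\rho$. Its Zariski closure $Z$ has dimension $1+\rho$. Near a generic point, $Z$ is smooth and is foliated by the jets of solution curves $\Gamma_\alpha$, $\alpha\in\C^\rho$, with $\Gamma_0=\Gamma$. The dual curve of $\Gamma_{\eps v}$ is $y=\eps e_v(u)+O(\eps^2)$. Up to a non-vanishing factor $e_v$ is the normal displacement, so $v\mapsto e_v$ is linear and injective.

Fix a generic initial orbit $\ell_*$ close to a generic tangent orbit. For $\ell_0$ near $\ell_*$ and small $\alpha=(\alpha_1,\dots,\alpha_n)$, consider the chain with mirrors $\Gamma_{\alpha_1},\dots,\Gamma_{\alpha_n}$, and its composite map $\Phi_\alpha:\ell_0\mapsto\ell_n$. The points $(\ell_0,z_1,\dots,z_n)$ so obtained fill an open piece of an algebraic variety, with coordinates $(\ell_0,\alpha)$. Let $W_n$ be the Zariski closure of the leaf $\alpha=0$. Its function field is $K$.

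\smallskip\noindent\emph{Step 1: $\dim W_n=2+n\rho$.}
For $n=1$ this holds because the angle of incidence is independent of the impact point. Let $n\ge2$ and $k=\dim W_n-\dim W_{n-1}$. Clearly $k\le\rho$, and we must show $k\ge\rho$.

The derivatives with respect to $\ell_0$ at fixed $\alpha$ are rational vector fields tangent to the leaf $\alpha=0$. Hence they are tangent to $W_n$. So near our generic point $W_n=U\times\mathcal A$, where $U$ is a neighborhood of $\ell_*$ and $\mathcal A\subset\C^{n\rho}$ is smooth.

For $i\ne j$ the parameters $s_i,s_j$ are independent, so $(z_i,z_j):W_n\to Z\times Z$ is dominant. By genericity, $(\alpha_i,\alpha_j)$ is a submersion on $\mathcal A$. Therefore, for generic $v\in T_0\mathcal A$ and generic $u$, the numbers $e_{v_1}(u),\dots,e_{v_n}(u)$ are distinct.

Take $\alpha=\eps v+O(\eps^2)$ in $\mathcal A$. Continue the chain along a loop of initial orbits which, in the variable $Y$ of \eqref{eq:scaled}, encircles only $e_{v_n}(u)$. Then $\mathbf z=(\ell_0,z_1,\dots,z_{n-1})$ returns to its value. The jet $z_n$ becomes the jet $z_n'$ of the same mirror at its other intersection with $\ell_{n-1}$. Polynomial relations persist under continuation, so $(\mathbf z,z'_n)\in W_n$. This holds for an open set of $\alpha\in\mathcal A$, hence on all of $U\times\mathcal A$.

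For a finitely generated field of meromorphic functions on $U\times\mathcal A$, define the \emph{excess} as its transcendence degree minus its functional rank. This is the dimension of the kernel of the map from its K\"ahler differentials, with meromorphic coefficients, to meromorphic $1$-forms. So the excess cannot increase on passing to a subfield.

Both $z_n$ and $z'_n$ have transcendence degree at most $k$ over $\C(\mathbf z)$. Thus $\C(\mathbf z,z_n,z'_n)$ has transcendence degree at most $\dim W_n+k$, and excess at most $k$. Its subfield $\C(z_n,z'_n)$ has rank at most $2+\rho$, since both jets lie on $\Gamma_{\alpha_n}$. It has transcendence degree $2+2\rho$, since $z'_n=z_{n-1}$ at $\alpha=0$. Hence $\rho\le k$.

\smallskip\noindent\emph{Step 2: $K$ is algebraic over $E$.}
By Step 1, $(\ell_0,\alpha)$ are local coordinates on $W_n$. The generators of $E$ are $\ell_0$ and the Taylor coefficients of $\Phi_\alpha$ at $\ell_0$. If $K$ were not algebraic over $E$, the point $(\ell_*,0)$ would not be isolated in their common level set. There would be an analytic arc along which $\Phi_\alpha=\Phi_0$, and we could write it as $\alpha=\eps v+o(\eps)$ with $v\ne0$. Continuing this identity to $|y|\approx|\eps|$ and using \eqref{eq:scaled}, we get
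\begin{equation}\label{eq:roots}
\sum_{j=1}^n\sqrt{Y-e_{v_j}(u)}=n\sqrt Y\qquad\text{for large }|Y|,
\end{equation}
with all roots asymptotic to $\sqrt Y$. Expansion at infinity shows that all power sums of the $e_{v_j}$ vanish. So $v=0$, a contradiction.

\smallskip\noindent\emph{Step 3: $K=E$.}
An $E$-embedding of $K$ into an algebraic closure commutes with derivatives. It therefore takes the true chain to a competitor, which is again a generic point of $W_n$. By Lemma \ref{lem:comp}, it suffices to show that all its reflections are grazing. Suppose not. Let $R$ be the first transversal reflection, and $H$ the composition of the preceding ones.

The two chains together form a generic point of a correspondence in $W_n\times W_n$ which is generically finite over both factors. For generic $\ell_*$ near $\ell(s_*)$, this correspondence is locally the graph of a biholomorphism preserving the elements of $E$. So if we deform the mirrors of the competitor among solutions of the differential equation, the composite map is $\Phi_\alpha$, where $\alpha$ depends biholomorphically on the deformation.

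Deform only the mirror of $R$, with non-zero speed, and call the new reflection $R_\eps$. Then
\begin{equation}\label{eq:insert}
(\Phi_0\circ H^{-1})\circ(R^{-1}\circ R_\eps)\circ H=\Phi_\alpha,\qquad \alpha=\eps v+O(\eps^2),\quad v\ne0 .
\end{equation}
The map $R^{-1}\circ R_\eps$ equals $\mathrm{id}+O(\eps)$ on a full neighborhood of $\ell(s_*)$. In the scaled variables it is thus $(u,Y)\mapsto(u+O(\eps),Y+\psi(u)+O(\eps))$ for some function $\psi$. The other two factors are compositions of grazing reflections with dual curve $y=0$, and their coefficients add up to $nb$. Continue \eqref{eq:insert} to $|y|\approx|\eps|$. The $Y$-components give $\psi=0$, and then the $u$-components give \eqref{eq:roots}. Again $v=0$, a contradiction. \qed

\section{A rigidity result}\label{sec:rigidity}

\begin{theorem}\label{thm:cycle}
If $T$ has a real-analytic first integral $I$ in a neighborhood of a saddle cycle, and $I$ is nowhere locally constant, then $\Gamma$ is elliptic.
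\end{theorem}

This contains Theorem \ref{thm:local}. Together with Lemma \ref{lem:cycle} it gives Theorem \ref{thm:main}. For $h=0$ one first lifts the cycle and the integral to the Birkhoff billiard in $\tilde\Gamma$.

We argue by contradiction and assume that $\Gamma$ is not elliptic, so that Theorem \ref{thm:det} applies. Points of $\mathcal C$ and of its complexification are written as pairs $(P,p)$. At each periodic point $A$ of the cycle, factor $I-I(A)=\prod\varphi_i^{k_i}$ into irreducible holomorphic germs. We call the curves $C_i=\{\varphi_i=0\}$ the \emph{branches} at $A$. Choose an even $\nu$ such that $T^{\nu/2}$ fixes every periodic point of the cycle, and preserves every branch and every real half-branch. A \emph{connection} is a non-periodic orbit of $T^\nu$ in the cycle.

\subsection{Continuation of the separatrices}

\begin{proposition}\label{prop:cont}
For each connection, from $A$ to $B$, there are a surface $\Sigma=\C$ or $\Sigma=\C/\Pi\Z$ and a meromorphic map $\Psi(t,c)=(P,p)$, defined near $\Sigma\times\{0\}$ in $\Sigma\times\C$, with the following properties.
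\begin{itemize}
\item[(i)] $\Psi^*\omega=dt\wedge dc$. Near the ends of $\Sigma$ the map $\Psi$ is holomorphic, and $I\circ\Psi$ is one and the same function $I(c)$.
\item[(ii)] $\Psi(\cdot,0)$ extends to a rational map on the sphere $\overline\Sigma$. It sends the ends to $A$ and $B$, and their neighborhoods onto the branches which carry the connection.
\end{itemize}
Every branch at every periodic point of the cycle carries a connection.
\end{proposition}

\begin{proof}
\emph{Real times.} In the past the connection lies on a real half of a branch $C_0$ at $A$. The function $c=(\pm(I-I(A)))^{1/k_0}$ is a multivalued submersion near $C_0\setminus\{A\}$. Near the half-branch it has a real determination, which is invariant under $T^\nu$.

Let $v$ be a uniformizing parameter of $C_0$, positive on the half-branch. On $C_0$, the Hamiltonian field of $c$ is $\prod_{i\ne0}\varphi_i^{k_i/k_0}$ times that of $\varphi_0$, up to a constant, and the latter field is holomorphic in $v$. So the former is $v^{1+\beta}U(v)\partial_v$, with $U$ holomorphic, $U(0)\neq0$, and
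\begin{equation}\label{eq:beta}
1+\beta\ \ge\ \sum_{i\ne0}\frac{k_i}{k_0}\,(C_i\cdot C_0).
\end{equation}
Here $C_i\cdot C_0$ is the intersection multiplicity. Flowing a transversal gives a map $\Psi$ with $\Psi^*\omega=dt\wedge dc$. Since $T^\nu$ commutes with the flow,
\begin{equation}\label{eq:shift}
T^\nu\Psi(t,c)=\Psi(t+\tau(c),c),
\end{equation}
and after a change of signs $\tau(0)>0$. The connection needs infinitely many steps to reach $A$. Hence $\beta\ge0$, and $\Psi(t,0)\to A$ as $t\to-\infty$.

Formula \eqref{eq:shift} extends $\Psi$ analytically to a neighborhood of $\R\times\{0\}$. Since $I$ is invariant, near a late point of the connection $\Psi$ is a flow box of the analogous field at $B$. By analytic continuation it remains one, so $\Psi(t,0)\to B$ along a branch as $t\to+\infty$.

\smallskip\emph{The ends.} If $\beta=0$, we can choose the parameter so that $v=e^{\lambda t}$ with $\lambda>0$. If $\beta>0$, then $\beta$ is an integer, because $T^\nu$ acts holomorphically on $v$. In that case $v\sim\mathrm{const}\cdot(-t)^{-1/\beta}$ is holomorphic for $|t|$ large and $|\arg(-t)|<2\pi$. In both cases the complex flow continues $\Psi$ holomorphically near $c=0$, over a region which contains a left half-plane, with values near $A$. The same holds at $B$ with a right half-plane.

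\smallskip\emph{The strip between them.} Fix a closed disc $D\subset\C$ centered at $0$. For $j=k\nu+i$ with $0\le i<\nu$, \eqref{eq:shift} gives
\[
\ell_j\circ\Psi(t,c)=\ell_i\circ\Psi(t+k\tau(c),c).
\]
If $|j|$ is large, the right side is holomorphic near $D\times\{0\}$. By Theorem \ref{thm:det}, $P_0\circ\Psi$ and $\ell_0\circ\Psi$ are meromorphic there, and so is $p$. Thus $\Psi$ is meromorphic near $\C\times\{0\}$.

\smallskip\emph{Rationality.} Suppose that $\beta>0$ at one end, say at $A$. Then $\Psi(t,0)\to A$ as $t\to\infty$ in $\C$. So $\Psi(\cdot,0)$ is rational, $B=A$, and we take $\Sigma=\C$. Since $v(t)$ is now single-valued, $\beta=1$.

Otherwise $\Psi(\cdot,0)$ has an imaginary period $\Pi$ and has limits as $\operatorname{Re}t\to\pm\infty$. So it is rational in $e^{2\pi it/\Pi}$. Near $A$, the charts $\Psi(t,c)$ and $\Psi(t+\Pi,c)$ differ by a map which preserves $I$ and $\omega$ and is the identity on $c=0$. Hence $\Psi(t+\Pi(c),c)=\Psi(t,c)$ for a holomorphic $\Pi(c)$ with $\Pi(0)=\Pi$. The area-preserving change
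\[
(t,c)\mapsto\Big(\frac{\Pi}{\Pi(c)}\,t,\ \int_0^c\frac{\Pi(c')}{\Pi}\,dc'\Big)
\]
makes the period constant, and we take $\Sigma=\C/\Pi\Z$.

\smallskip\emph{The branches.} At a point of type (H), the only invariant branches are the stable and unstable manifolds, and both carry connections.

At a point of type (P), $\beta=0$ is impossible, because it would give an eigenvalue of modulus different from one. So $\beta=1$, and one real half of the branch leaves $A$ while the other approaches it. The two outgoing connections lie on different half-branches, hence on different branches $C_0,C_1$. Number them so that $k_0\le k_1$. Both are tangent to the only eigendirection of $DT^\nu(A)$, so $C_1\cdot C_0\ge2$. Now \eqref{eq:beta} leaves no room for a third branch.
\end{proof}

\subsection{A function without poles}
By the twist property (Appendix \ref{app:A}), two consecutive impact points cannot both be constant along a separatrix. So $P(t,0)$ is non-constant for some connection, and $\Gamma$ lies on a rational curve $X\subset\mathcal S$. We identify the normalization of $X$ with the Riemann sphere, so that $\Gamma$ is the real circle. For every connection, $P(t,c)$ lifts to a meromorphic map to this sphere.

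\begin{lemma}\label{lem:holo}
There is a rational function $g$ on $X$, finite and positive on $\Gamma$, such that $G=g/\sin^2\theta$ has the following property. For every connection, $G\circ\Psi$ is holomorphic near $\Sigma\times\{0\}$.
\end{lemma}
\begin{proof}
The quadratic differential $\Lambda\,dq\cdot dq$ on $X$ has degree $-4$. It is real and has no zeros or poles on $\Gamma$, so these come in conjugate pairs. Give a point where it has order $k$ the weight
\[
d=-k\quad\text{if }k>0,\qquad d=\max(-k-2,0)\quad\text{if }k\le0 .
\]
The total weight is even, and it is at most $0$. This is clear if no pole has order at least $3$. Otherwise there are at least two such poles, and the total is at most $4-2-2$. Hence there is a rational function $g$, finite and positive on $\Gamma$, whose order at every point is at least $d$.

In a local coordinate $\zeta$ on the sphere put $\xi=p\cdot q_\zeta$, $\eta=q_\zeta\wedge p$ and $Q=\Lambda\,q_\zeta\cdot q_\zeta$. Then
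\[
\xi^2+\eta^2=Q(\zeta),\qquad \sigma:=\sin^2\theta=\eta^2/Q,\qquad d\xi\wedge d\zeta=\omega=dt\wedge dc .
\]
We must show that $\ord\sigma\le\ord g$ along each irreducible curve of the $(t,c)$-space. For the curves $c=\mathrm{const}$ this is clear near the ends of $\Sigma$. On any other curve we work at a generic point. If $\ord\sigma>0$, then $\ord Q=2\ord\xi$, so that
\begin{equation}\label{eq:even}
\ord\sigma=2\ord\eta-2\ord\xi\ \ge\ 2 .
\end{equation}

Suppose first that the curve is not mapped to a zero or a pole of $Q$. Then $\ord g\ge0$. If we had $\ord\sigma>0$, the form $\omega=-(Q/2\xi)\,d\sigma\wedge d\zeta$ would vanish on the curve by \eqref{eq:even}. This is impossible.

Suppose now that the curve is mapped to a point $\zeta=0$ where $Q$ has order $k\neq0$. Choose coordinates $(v,c)$ with $\zeta=v^e$, $e\ge1$. Then $\ord g\ge ed$. Since $\omega=e\,v^{e-1}\partial_c\xi\;dc\wedge dv$ has neither zeros nor poles,
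\[
\ord\xi\le\ord\partial_c\xi=1-e\le0 .
\]
If $k>0$, the identity $\sigma=1-\xi^2/Q$ gives $\ord\sigma\le-ek=ed$. If $k<0$, we may assume $\ord\sigma>0$. Then
\[
\ord\sigma\le\ord\partial_c\sigma=\ord(\xi\,\partial_c\xi/Q)=1+\tfrac12e(-k-2).
\]
By \eqref{eq:even}, $\ord\sigma\le2(\ord\sigma-1)\le e(-k-2)\le ed$.
\end{proof}

\begin{lemma}\label{lem:inv}
$G\circ T=G$ near $\theta=0$.
\end{lemma}
\begin{proof}
The periodic points and the connections form a finite graph. Consider one connected component. On it $I$ takes a single value $I_0$. Around each vertex $A$ take a small closed ball $\mathcal B_A\subset\C^2$ on which $I$ and $G$ are holomorphic.

By Proposition \ref{prop:cont}, each point of $\partial\mathcal B_A\cap\{I=I_0\}$ is of the form $\Psi(t,0)$, for some connection and some $t$ at which $\Psi$ is locally biholomorphic. Finitely many such charts cover these compact sets. In each $\Sigma$ choose a compact disc or annulus $D$ which contains the relevant values of $t$ in its interior, and is so large that $\Psi(\partial D\times\{0\})$ lies in the open balls.

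For $e$ close to $I_0$, consider the disjoint union of the compact curves $\mathcal B_A\cap\{I=e\}$ and $D\times\{c\}$, where $c$ is small and $I(c)=e$. By Lemma \ref{lem:holo}, $G$ is holomorphic on each piece. Each boundary point of a piece corresponds under $\Psi$ to an interior point of another. So $|G|$ attains its maximum at an interior point, and $G$ is constant on a curve inside $\{I=e\}$.

There are uncountably many such $e$. Hence $dI\wedge dG$ vanishes identically on one ball or near one $D\times\{0\}$. By connectedness it vanishes near every vertex of the component. This applies to each component, so to both $A$ and $TA$. Therefore $dG\wedge d(G\circ T)=0$ near $A$, and by analyticity on all of $\mathcal C$.

Near $\theta=0$ the level sets of $G$ are nested essential circles, and we have shown that $T$ maps each of them to another. Since $T$ preserves the area between such a circle and $\theta=0$, it fixes each of them.
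\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
We use the Levi-Civita variable $w$ in the Kepler case, and put $w=q$ in the Birkhoff case. Let $N$ be the inward normal to the table with length $1/(|\dot w|\sqrt g)$. It depends only on the boundary point. By Lemma \ref{lem:inv}, a short arc from $w_0$ to $w_1$ satisfies $N_0\cdot\dot w_0+N_1\cdot\dot w_1=0$.

Let $\tau$ be the duration of the arc. Put $y=\cosh(\sqrt h\,\tau)$ in the Kepler case, and $y=1$ in the Birkhoff case. By \eqref{eq:LC}, the velocities $\dot w_0$ and $\dot w_1$ are the same multiple of $w_1-yw_0$ and $yw_1-w_0$. So
\begin{equation}\label{eq:joach}
N_0\cdot w_1-N_1\cdot w_0=y\,(N_0\cdot w_0-N_1\cdot w_1).
\end{equation}

In the Birkhoff case put $\hat w=(w,1)$ and $\hat N=(N,-N\cdot w)$. Then \eqref{eq:joach} says that $\hat N_0\cdot\hat w_1=\hat N_1\cdot\hat w_0$. Fixing three non-collinear points $w_1$, we get $\hat N=M\hat w$ for a constant matrix $M\ne0$, which must be symmetric. Since $M\hat w\cdot\hat w=0$, the curve $\Gamma$ is a conic.

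In the Kepler case, suppose first that $N\cdot w$ is constant. The same argument gives $N=Mw$ with $M\ne0$ symmetric. So $Mw\cdot w$ is constant, and $\tilde\Gamma$ is an ellipse. If $N\cdot w$ is not constant, then \eqref{eq:joach} shows that $y$ is rational on $\hat X\times\hat X$, where $\hat X$ is a finite cover of $X$ carrying $w$ and $N$. The energy relation in \eqref{eq:LC} reads
\[
2a\,y^2-2(w_0\cdot w_1)\,y+r_0+r_1-2a=0,\qquad\text{that is}\qquad (2ay-w_0\cdot w_1)^2=\Delta .
\]
So Lemma \ref{lem:square} applies. In every case $\Gamma$ is elliptic, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
By Moser's theorem \cite{Mo}, near the hyperbolic point $A$ there are analytic coordinates whose product $J$ is invariant under the return map. The Taylor series at $A$ of a smooth integral $I$ is a formal series $\hat\phi(J)$. Suppose that $\hat\phi$ is not constant, and let $\phi$ be a smooth function with this Taylor series. Then $I-\phi(J)$ is invariant and flat at $A$. By iteration, it is flat along the local stable and unstable manifolds.

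Let $T^n$ carry a point of the homoclinic orbit from the local unstable manifold to the local stable one. At that point $\hat\phi(J\circ T^n)=\hat\phi(J)$ as formal series. Hence $J\circ T^n=\chi(J)$, where $\chi$ is a real series with $\hat\phi\circ\chi=\hat\phi$, so that $\chi\circ\chi=\mathrm{id}$. The series $\chi$ converges, because $J$ is a local coordinate there. Now $J\,\chi(J)$, transported along the orbit, is an analytic integral near a hyperbolic cycle. This contradicts Theorem \ref{thm:local}.
\end{proof}

\section{Final remarks and comments}

\begin{enumerate}
\item Theorem \ref{thm:main} covers the tables with a focal point of the second kind constructed in \cite{BBDT}, for which the evidence there was numerical.
\item We prove non-integrability, not chaos. A separatrix could fail to split and still have no analytic integral nearby. Whether every table other than a focused ellipse has positive topological entropy at every $h>h_*$ is left open.
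\item Analyticity of $\Gamma$ and the inequality $h>h_*$ are used throughout. We make no claim about finitely smooth tables, lower energies, or a center outside the table. Nor do we treat the Keplerian analogue of \cite{OA1,OA2}, in which only a neighborhood of the boundary is foliated.
\end{enumerate}

\appendix
\section{Proofs of Lemmas \ref{lem:pencils} and \ref{lem:cycle}}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:pencils}]
The Birkhoff case is projective duality for a curve without inflections.

In the Kepler case let $\beta\in(0,\pi)$ be the angle from $\gamma$ to $\dot\gamma$. Let $\mathbf e$ be the unit vector obtained by rotating $\gamma/r$ through $2\beta$, and $\mathbf e^\perp$ its rotation through $\pi/2$. Put $d=2a-r$, which is non-zero. The definition of $F$ gives $F=\gamma+d\,\mathbf e$ for the tangent orbit.

The vector $\mathbf e$ turns at the rate $\varpi=2\kappa-r^{-1}\sin\beta$. Hence
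\[
\dot F=(d\varpi-\sin\beta)\,\mathbf e^\perp=2d\,(\kappa-\kappa_0)\,\mathbf e^\perp\ne0 ,
\]
where the second form holds because $\dot F=0$ along a Keplerian arc. We measure curvatures in the $F$-plane towards $\mathbf e$. The dual curve has curvature $-\varpi/(d\varpi-\sin\beta)$. By \eqref{eq:inc}, the pencil of $P(s)$ is a tangent circle of curvature $-1/d$. Taking for $y$ the signed distance from the dual curve, we get
\[
2m=\frac{\varpi}{d\varpi-\sin\beta}-\frac1d=\frac{\sin\beta}{2d^2(\kappa-\kappa_0)}>0 .
\]

The equations $\langle\ell,P\rangle=\langle\dot\ell,P\rangle=0$ define a line. It meets the smooth conic $\ell(s)$ in at most two points. The point $(F\mp d_\pm\mathbf e,\,2a-d_\pm)$ satisfies both equations as soon as it lies on $\mathcal S$, and this happens for
\[
\frac1{d_\pm}=\frac{4a\mp2F\cdot\mathbf e}{4a^2-F\cdot F},\qquad\text{so that}\qquad\frac1{d_+}+\frac1{d_-}=\frac{2\mu}{L^2}.
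\]
The value $d_+=d$ gives $P(s)$, and $d_-$ gives $P^*(s)$. We have $1/d_->0$, because $|F|<2a$ if $h<0$, and $d<0$ if $h>0$. So $P^*(s)$ is finite. Its pencil has curvature $1/d_-$, whence $2m^*=2m+2\mu/L^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cycle}]
We first check the twist property, that is, the absence of conjugate points at consecutive impacts. By Jacobi's classical results \cite[Ch.~IV]{Wi}, there are no conjugate points for $h\ge0$. For $h<0$, the first point $q_1$ conjugate to $q_0$ satisfies $r_0+r_1+|q_0-q_1|=4a$.

Let $h<0$. The closed regular curve $P^*(s)$ is tangent to the ellipses $\ell(s)$, so its polar angle is strictly monotone. This angle never equals that of $P(s)$, so it has degree one.

Fix the ray from the origin through $\gamma(s_0)$. The distance at which $\ell(s)$ crosses this ray is critical in $s$ only when the crossing point is $P(s)$ or $P^*(s)$. So it has exactly two critical points. Since $\kappa>\kappa_0$, the point $s=s_0$ is a local minimum, and hence the strict global minimum. Thus each $\ell(s)$ encloses $\Omega$ and touches $\Gamma$ only at $\gamma(s)$.

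Given $q_0,q_1\in\overline\Omega$, choose $\gamma(s)$ different from both, and let $F$ be the second focus of $\ell(s)$. Then $r_i+|q_i-F|<2a$, and so $r_0+r_1+|q_0-q_1|<4a$. This proves the twist property.

So $T$ is a monotone twist map. Its generating function is the Jacobi length $S(s_0,s_1)$, defined for $0<s_1-s_0<2|\Gamma|$, with $S_{12}>0$. The arc with $s_1=s_0+|\Gamma|$ is radial, so $S(s,s+|\Gamma|)$ is a strictly increasing function of $r(s)$. As $r$ is analytic and not constant, it has finitely many global maxima. Each of them gives a fixed point of $T$.

We use the following result of Aubry--Mather theory \cite[\S\S5, 7]{Ba}. If $s_-<s_+$ are adjacent global maxima of $S(s,s+|\Gamma|)$ on $\R$, then there is an orbit along which $s_n-n|\Gamma|$ increases strictly from $s_-$ to $s_+$, and another along which it decreases strictly from $s_+$ to $s_-$.

At a maximum $S_{11}+2S_{12}+S_{22}\le0$, so $\operatorname{tr}DT=-(S_{11}+S_{22})/S_{12}\ge2$. Also $DT\ne\mathrm{id}$ by the twist property. Hence each of these fixed points is of type (H) or (P).
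\end{proof}

\section{Proof of Proposition \ref{prop:trans} for $\rho=\infty$}\label{app:B}

Write $f_j^{(i)}=f^{(i)}(x_j)$. Let $K^k$ be the field generated by $\ell_0$ and the jets of order at most $k$ at $P_1,\dots,P_n$.

\smallskip\noindent\emph{Step 1: the $f_j^{(i)}$ with $i\ge2$ are algebraically independent over $K^1$.}
By induction on $n$, it suffices to show that $x_n,f_n',f_n'',\dots$ are independent over $K_0=\C(\ell_0,z_1,\dots,z_{n-1})$. Suppose not. Differentiating a relation shows that $\C(z_n)$ is algebraic over a field $K'$ generated by $K_0$ and a finite jet at $P_n$.

Let $D\ne0$ be a derivation along the level curves of $x_n$ which preserves $K'$. It kills $\C(z_n)$. So it kills the coefficients of the monic minimal polynomials over $K'$ of the elements of $\C(z_n)$. Since $\rho=\infty$, the field $K'\cap\ker D$ has infinite transcendence degree.

On the other hand, by the induction hypothesis, for large $k$ the field $K'$ is obtained from a finitely generated field $K''$ by adjoining the independent variables $f_j^{(i)}$ with $j<n$ and $i>k$. Suppose that an element of $K'$ depends on some of these, and let $f_j^{(i)}$ be one of highest order. Its $D$-derivative contains $f_j^{(i+1)}$ with a non-zero coefficient, because $Dx_j\ne0$. So $K'\cap\ker D\subset K''$, a contradiction.

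\smallskip\noindent\emph{Step 2: the set of directions $\{[dx_1],\dots,[dx_n]\}$ is defined over $E$.}
For $k\ge3$, the derivative of order $k-1$ of $\ell_0\mapsto\ell_n$ has the form
\[
\Theta_k=\sum_{j=1}^n f_j^{(k)}\,(dx_j)^{k-1}\otimes v_j+(\text{terms in }K^{k-1}).
\]
Here $v_j\neq0$ is the variation of $\ell_n$ caused by tilting the $j$-th mirror at $P_j$. Both $dx_j$ and $v_j$ are defined over $K^2$. The directions $[dx_j]$ are distinct. For $k>n$, the $(k-1)$-th powers of any $n+1$ pairwise non-proportional linear forms are independent. So the tensors $(dx_j)^{k-1}\otimes v_j$ are independent, and their span determines the set $\{[dx_j]\}$.

Let $E^k$ be generated by $\ell_0$ and the derivatives of $\ell_n$ of order less than $k$. For large $k$ we have $K^k=K^{k-1}E^k$. So the transcendence degree of $K^k$ over $E^k$ does not increase, and is eventually constant. From then on, $\Theta_k$ has transcendence degree $n$ over $E^{k-1}$, as it has over $K^{k-1}$ by Step 1.

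The locus of $\Theta_k$ over $K^{k-1}$ is an affine space parallel to the span above. It lies in the locus over $E^{k-1}$, which has the same dimension. Hence the span is the tangent space of the latter locus at $\Theta_k$, and so it is defined over $E^k$.

\smallskip\noindent\emph{Step 3: $P_1$ is defined over $E$.}
The point $P_1$ is one of at most two points of $\ell_0$ whose pencil is tangent to $\ker dx_1$. By Step 2 it is algebraic over $E$. Let $P'$ be a conjugate. Conjugation commutes with derivatives and permutes the directions $[dx_j]$. So the pencils of $P'$ are the level curves of some $x_j$. If $j=1$, then $P'=P_1$.

Suppose that $j\ne1$. A change of $f_1''$ adds a non-zero multiple of $dx_1$ to $dx_j$, so $[dx_j]$ depends on $f''_1$. Now $P'$ is algebraic over $\C(\ell_0,[dx_j])\subset K^2$, and together with $\ell_0$ it determines $[dx_j]$. Hence $P'$ depends on $f_1''$. Its derivative along the level curves of $x_j$ then contains $f_1'''$ with a non-zero coefficient. By Step 1 this derivative is non-zero, although $P'$ is constant on those curves. This is a contradiction.

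So $P_1$ is defined over $E$, and so are $z_1$ and $\ell_1$. Induction on $n$, applied to the chain from $\ell_1$ to $\ell_n$, gives $K=E$. \qed

\end{document}
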